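\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amscd}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\pa}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\hw}{\operatorname{hw}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\Int}{\operatorname{int}}
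\newcommand{\infl}{\operatorname{infl}}
\newcommand{\id}{\mathrm{id}}

\title[Lagrangian immersions with one double point]{Exact Lagrangian immersions with one double point: Gauss map and signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that a closed orientable manifold $K$ has an exact Lagrangian immersion into $\C^n$ with a single double point, of Maslov grading different from $1$. Ekholm and Smith showed that $K$ is a homotopy sphere, which bounds a parallelizable manifold under a hypothesis on the Gauss map. We prove that this hypothesis always holds, and that for $n=4k-1$ the bounding manifold can be taken to have signature zero. Hence $K$ is diffeomorphic to $S^n$ unless $n=4$ or $n\equiv1\pmod 4$, and in the latter case the Kervaire sphere is the only other possibility. The proof constructs a generating function and applies the $G$-signature theorem to its difference function. It requires the injectivity of the Hatcher--Waldhausen map on homotopy groups, which we also prove.
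\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a closed connected orientable $n$-manifold and let $f\colon K\to\C^n=T^*\R^n$ be an exact Lagrangian immersion. By Gromov's theorem \cite{Gromov}, $f$ is not an embedding. The Whitney immersion $(x,y)\mapsto(1+iy)x$ of the unit sphere in $\R^n\times\R$ shows that one transverse double point can suffice. If $f$ has Maslov index $2j$, a double point $a$ has a grading $|a|_{2j}\in\Z/2j$, that of the corresponding Reeb chord of the Legendrian lift. For the Whitney sphere $j=0$ and $|a|=n$. The tangent planes of $f$ define the stable Gauss map $Gf\colon K\to U/O$.

Extending their even-dimensional work \cite{ES1}, Ekholm and Smith proved the following \cite[Theorem 1.1]{ES2}. If $a$ is the only double point and $|a|_{2j}\neq1$, then
\begin{equation}\label{eq:ES}
j=0,\qquad |a|=n,\qquad K\simeq S^n .
\end{equation}
If moreover $Gf$ is homotopic to the stable Gauss map of the Whitney sphere, then $K$ lies in the group $bP_{n+1}$ of homotopy spheres bounding parallelizable manifolds. This leaves two questions. For $n=4k+1$ and $n=8k+3$ the hypothesis on $Gf$ is not automatic for reasons of dimension. For $n=4k-1$ the group $bP_{n+1}$ is large: its order is $28$, $992$, $8128$ for $n=7,11,15$.

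\begin{Theorem}\label{thm:main}
Let $n\geq3$, and let $f\colon K\to\C^n$ be an exact Lagrangian immersion of Maslov index $2j$ with exactly one double point $a$, which is transverse and has $|a|_{2j}\neq1$.
\begin{enumerate}
\item The map $Gf$ is null-homotopic, and $K$ is a homotopy sphere which bounds a parallelizable manifold.
\item If $n\not\equiv1\pmod4$ and $n\neq4$, then $K$ is diffeomorphic to $S^n$. If $n\equiv1\pmod4$, then $K$ is diffeomorphic to $S^n$ or to the Kervaire sphere.
\item If $K=S^n$, then $f$ is regularly homotopic through Lagrangian immersions to the Whitney immersion.
\end{enumerate}
\end{Theorem}

The grading hypothesis cannot be dropped, since every odd-dimensional homotopy sphere has an exact Lagrangian immersion with one double point \cite{EEMS}. Part (3) answers the question, raised in the section on signatures in \cite{ES2}, of which regular homotopy classes occur in dimension $8k-1$. One would like to conclude that $K$ is always the standard sphere. We do not exclude the Kervaire sphere (see Remark \ref{rem:Kervaire}), and we say nothing about exotic $4$-spheres.

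Theorem \ref{thm:main} may be compared with what is known for embedded Lagrangian homotopy spheres in $T^*S^n$. Their stable Gauss maps are trivial \cite{Kragh,ACGK}, and their classes modulo $bP_{n+1}$ are constrained by \cite{Abouzaid,EKS,PS,AACK,AG}. None of those results distinguishes the elements of $bP_{n+1}$ from one another.

Of \cite{ES2} we use only \eqref{eq:ES}. In place of moduli spaces of disks we construct a generating function for two distant copies of the Legendrian lift. We start from two nearby copies, by the doubling method of Guillermou \cite{Guillermou} in the form given in \cite{ACGK}, and push them apart. Unlike in the embedded case, the copies cross once. The obstruction to crossing can be removed by twisting with an element of $\pi_{n-1}(G/O)$. We show that the Hatcher--Waldhausen map to the stable $h$-cobordism space $\cH$ of a point kills this element, and then apply the following result.

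\begin{Theorem}\label{thm:hw}
The map $\hw\colon G/O\to\cH$ is injective on all homotopy groups.
\end{Theorem}

B\"okstedt proved that $\hw$ is a rational equivalence \cite{Bokstedt}, and Rognes proved $2$-primary injectivity in low degrees \cite{Rognes}. The idea of controlling Gauss maps by means of $\hw$ is due to Kragh \cite{Kragh}; see also \cite{ACGK}. Courte and Shende \cite{CS} study which sheaves of spectra lift to generating functions. Sections \ref{sec:cross} and \ref{sec:tubes} are close in spirit to their work, although we do not use their results. Our use of an involution to detect $bP_{n+1}$ was suggested by Weiss' work on Morse perfection \cite{Weiss}.

Section \ref{sec:gf} sets up generating functions and sheaves. Section \ref{sec:cross} studies the crossing, and Section \ref{sec:tubes} constructs the generating function. In Section \ref{sec:filling} we build the filling and compute its signature. Theorem \ref{thm:hw} is proved in Appendix \ref{app}, which is independent of the rest.

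For $n=4$, Theorem \ref{thm:main} follows from \eqref{eq:ES} and \cite{KM}, because $\pi_4(U/O)=\pi_4(U)=0$. We assume from now on that $n\neq4$.

\section{Generating functions and doubling}\label{sec:gf}

\subsection{The Legendrian lift}
Let $\Lambda\subset J^1\R^n$ be the Legendrian lift of $f$. We use coordinates $(x,y,z)$ and write $T_s$ for translation by $s$ in $z$. The Reeb chord of $\Lambda$ lies over a point $x_0$, runs from $a^-$ to $a^+$, and has length $\ell$. After a linear symplectomorphism and a small perturbation we may assume the following.
\begin{itemize}
\item $\Lambda$ is real analytic.
\item Near $a^\pm$ it is the $1$-jet graph of a function $z^\pm$, and $z^+-z^-$ has a non-degenerate maximum at $x_0$.
\item No other point of $\Lambda$ over $x_0$ has the same height as $a^+$ or $a^-$.
\end{itemize}

\subsection{Tame functions}
For a function $F(x,v)$ on an open subset of $\R^n\times\R^N$, let $\Sigma_F=\{\pa_vF=0\}$ and let $\Lambda_F\subset J^1\R^n$ be the image of $\Sigma_F$ under $(x,\pa_xF,F)$. We say that $F$ \emph{generates} $\Lambda_F$ if $\pa_vF$ is transverse to $0$ and $\Sigma_F$ embeds. We shall also use functions for which transversality fails.

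Call $F$ \emph{tame} if it is defined everywhere and equals $v_N$ outside a compact set. To \emph{stabilize} $F$ is to add a non-degenerate quadratic form in new fiber variables, and then to restore tameness by a cut-off near infinity and a fiberwise change of coordinates.

\begin{Lemma}\label{lem:lift}
Let $F$ be tame, and let $\phi_s$ be a compactly supported contact isotopy with Hamiltonian $H_s$. There is a smooth family of tame functions $F_s$, starting at a stabilization of $F$, with $\Lambda_{F_s}=\phi_s(\Lambda_F)$ and $\pa_sF_s=H_s$ along $\Sigma_{F_s}$. The sets $\Sigma_{F_s}$ are identified with $\Sigma_F$, compatibly with $\phi_s$ and preserving transversality where it holds.
\end{Lemma}

This is Chekanov's lifting theorem \cite{Chekanov}; see also \cite{ACGK}. It is usually stated for generating functions, but the proof does not use transversality. A contactomorphism close to the identity is described by a small compactly supported function $G(X,y,z)$, and one replaces $F$ by
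\[
F(x,v)+y\cdot(X-x)+G\bigl(X,y,F(x,v)\bigr),
\]
with base variable $X$ and fiber variables $(v,x,y)$. One then iterates.

\subsection{Sheaves}
Sheaves take values in spectra unless we say otherwise. Write $\bS$ for the sphere spectrum, and $V_Z$ for the constant sheaf with stalk $V$ on a locally closed set $Z$, extended by zero. We regard $J^1\R^n$ as an open subset of the cosphere bundle of $\R^n\times\R$, so that the microsupport of $\bS_{\{z\geq g(x)\}}$ is the $1$-jet graph of $g$. A tame function defines the sheaf
\[
\cS(F)=\pi_!\,\bS_{\{F(x,v)\leq z\}},\qquad \pi(x,v,z)=(x,z).
\]
Its stalks are the cochain spectra of the pairs $(\{F_x\leq z\},\{F_x\ll0\})$. It has compact support, and microsupport in $\Lambda_F$. Stabilizing $F$ shifts it; we suppress such overall shifts. We use two further facts.

\smallskip
(S1) \cite{GKS}; see \cite{NS,Kuo} for general coefficients. Let a compact set $X\subset J^1\R^n$ be moved by a compactly supported contact isotopy. A sheaf microsupported in $X$ extends, uniquely and functorially, to a sheaf on $\R^{n+1}\times[0,1]$ microsupported in the movie of $X$. This transport preserves compactness of supports. Along smooth Legendrian parts of $X$ which are only translated in $z$, it preserves microstalks and the sheaves $\mu hom$. By uniqueness, the sheaves $\cS(F_s)$ of Lemma \ref{lem:lift} are the transports of $\cS(F)$.

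\smallskip
(S2) \cite{Li}. Let $\cA,\cA'$ be compactly supported sheaves over a field, microsupported in $\Lambda$, with perfect microstalks $V,V'$. Then $\mu hom(\cA,\cA')$ is a local system on $\Lambda$, and there is an exact triangle
\begin{equation}\label{eq:sato}
\Hom(\cA',\cA)^\vee[-n-1]\longrightarrow\Hom(\cA,\cA')\longrightarrow C^*\bigl(\Lambda;\mu hom(\cA,\cA')\bigr).
\end{equation}
The complex $\Hom(\cA,T_c\cA')$ vanishes for $c\gg0$. For $c\geq0$ it changes only at lengths of Reeb chords, each of which contributes a shifted copy of $\Hom(V,V')$ \cite[Section 6]{Li}. As $\Lambda$ has one chord, $\Hom(\cA,\cA')\simeq\Hom(V,V')[e]$, with $e$ independent of the sheaves.

\subsection{Doubling}
Fix a smooth family of functions $D_\alpha(t)$, $\alpha\in[-1,1]$, equal to $t$ if $\alpha=-1$ or $|t|$ is large. We require that $D_\alpha$ has no critical point for $\alpha<0$ and a birth for $\alpha=0$. For $\alpha>0$ it has one local minimum $t_-$ and one local maximum $t_+$, with values $0$ and $1$ when $\alpha=1$.

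Let $h$ be a function on an open set $\cU\subset\R^n\times\R^N$ with $\Sigma_h$ compact. Choose $\alpha\colon\cU\to[-1,1]$ equal to $1$ near $\Sigma_h$ and to $-1$ outside a compact set. For small $s>0$ the function
\[
h(x,v)+sD_{\alpha(x,v)}(t)
\]
has fiberwise critical set $\Sigma_h\times\{t_-,t_+\}$, with image $\Lambda_h\cup T_s\Lambda_h$. Cutting off $h$ where the $t$-derivative is positive, and rescaling $t$, gives a tame function, the \emph{double} of $h$ \cite{ACGK}. Pushing forward along $t$ first, one sees that its sheaf is
\begin{equation}\label{eq:double}
\pi_!\,\bS_Z,\qquad Z=\{\alpha>0,\ \ h+sD_\alpha(t_-)\leq z<h+sD_\alpha(t_+)\}\subset\cU\times\R .
\end{equation}

\subsection{Twisted local systems}\label{ssec:twisted}
Choose a small closed ball $D\subset\R^n\setminus\{x_0\}$ over which one sheet of $\Lambda$ is the $1$-jet graph of a function $g$. Let $D_0\subset D$ be a smaller concentric closed ball, and put $A=\Int D\setminus D_0$. Let $\Lambda^\circ$ be $\Lambda$ with the part of this sheet over $D_0$ removed.

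Since $n\neq4$, the closure of $\Lambda^\circ$ is a smooth disk. Any two Legendrian disks are isotopic, so it lies in a Legendrian unknot. The standard unknot has a tame generating function. By Lemma \ref{lem:lift}, $\Lambda^\circ$ is therefore generated by a function $h$ on an open set $\cU$, which we take to be a thin neighborhood of $\Sigma_h$. Near the chosen sheet over $A$ we may write $h=g(x)+Q_x(v)$, where $Q$ is a family of non-degenerate quadratic forms. Let $\xi$ be its negative bundle, and let $E$ be the local system on $A$ of cochain spectra of the spheres $S^{\xi_x}$.

Write $\mu^\pm$ for the fiberwise Morse index of $h$ at $a^\pm$. The front formula for the grading \cite{EES} reads $|a|=\mu^+-\mu^-+n-1$. So \eqref{eq:ES} gives
\begin{equation}\label{eq:index}
\mu^+=\mu^-+1 .
\end{equation}

Formula \eqref{eq:double} defines a sheaf $\cG_s$ from $h$, if we take $\alpha$ independent of $x$ along the end of $\cU$ over $A$. Over $\Int D$ it is a sum $\cG_s'\oplus\cG_s''$, where $\cG_s''$ comes from that end. Over $A$ we have $\cG_s''=E_{\{g\leq z<g+s\}}$.

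\begin{Definition}
A \emph{twisted local system} is a spectrum $V$ together with an extension $u$ of the local system $V\otimes E$ from $A$ to $\Int D$. Its sheaf $\cF_s^{V,u}$ is obtained by gluing $V\otimes\cG_s$ over $\R^n\setminus D_0$ to $(V\otimes\cG_s')\oplus u_{\{g\leq z<g+s\}}$ over $\Int D$.
\end{Definition}

For small $s$ these sheaves form a family microsupported in the movie of $\Lambda\cup T_s\Lambda$. The two copies are disjoint for $0<s<\ell$, so (S1) defines $\cF_s^{V,u}$ for all such $s$, functorially in $(V,u)$. By \eqref{eq:index}, its microstalks at $a^+$ and at $T_sa^-$ are both naturally $V[-\mu^+]$.

\section{Crossing the double point}\label{sec:cross}

\subsection{The obstruction}
Fix a small box $B\times I$ around the image of $a^+$ in $\R^n\times\R$, with $B$ a round ball in a Morse chart for $z^+-z^-$. Fix $s<\ell$ close to $\ell$. The front of $\Lambda\cup T_s\Lambda$ meets the box in the graphs of
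\[
z_0=z^+\qquad\text{and}\qquad z_1=z^-+s ,
\]
and $\Omega=\{z_0\geq z_1\}$ is a closed disk in $B$.

Let $\cF$ be a sheaf whose microsupport over the box lies in these two sheets, with microstalks $C_0$ and $C_1$. On the box, $\cF$ maps to the constant sheaf on its stalk at the bottom. Let $\cF'$ be the fiber of this map.

\begin{Lemma}\label{lem:lens}
There is a natural exact triangle $(C_0)_{\{z\geq z_0\}}\to\cF'\to(C_1)_{\{z\geq z_1\}}$. It is classified by an element $w(\cF)\in\pi_{n-1}\Hom(C_1,C_0)$.
\end{Lemma}

\begin{proof}
The sheaf $\cF'$ vanishes below both graphs and has a constant stalk $C$ above both. Between the graphs it has the constant stalk $C_1$ over $\Int\Omega$, and is locally constant over $B\setminus\Omega$. Along $\pa\Omega$, the microsupport condition says that $C$ maps isomorphically to the sum of the two intermediate stalks. So the fiber $C_0$ of $C\to C_1$ maps isomorphically to the intermediate stalk over $B\setminus\Omega$. This gives the triangle. It is natural, and is classified as stated, because
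\begin{align*}
\Hom(\bS_{\{z\geq z_0\}},\bS_{\{z\geq z_1\}})&=C^*(B,\Int\Omega)=0,\\
\Hom(\bS_{\{z\geq z_1\}},\bS_{\{z\geq z_0\}})&=C^*(B,B\setminus\Omega)=\bS[-n].\qedhere
\end{align*}
\end{proof}

\subsection{Crossing}
Let $\beta$ be a bump function on $B$ equal to $1$ near $x_0$. Let $\Lambda^\sharp$ be $T_s\Lambda$ with $z_1$ replaced by $z_1^\sharp=z_1+2(\ell-s)\beta$. For $r$ small and $s$ near $\ell$, the functions $z^+$ and $z^-+s+r\beta$ share a $1$-jet only if $s+r=\ell$. Increasing $s$ past $\ell$ and then decreasing $r$ to $0$ therefore gives an isotopy, in the complement of $\Lambda$, from $\Lambda^\sharp$ to $T_R\Lambda$ for any $R>\ell$.

\begin{Lemma}\label{lem:cross}
\begin{enumerate}
\item Let $\cF$ be microsupported in $\Lambda\cup T_s\Lambda$, with $w(\cF)=0$. Then there is a sheaf microsupported in $\Lambda\cup\Lambda^\sharp$ which is microlocally isomorphic to $\cF$ along $\Lambda$. The same holds for sheaves over a field.
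\item Let $F$ be tame. Suppose that for $x\in B$ its critical points with value in $I$ are two Morse points $c_0,c_1$ of the same index, with values $z_0,z_1$. If $w(\cS(F))=0$, then a stabilization of $F$ can be modified over the box so as to replace $z_1$ by $z_1^\sharp$, without changing its fiberwise critical set or any other critical value.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) A splitting of the triangle gives a map $(C_1)_{\{z_1\leq z<z_1^\sharp\}}\to\cF$. Its source has compact support in the box and microsupport disjoint from $\Lambda$. The cofiber is the required sheaf.

(2) This is a disjunction argument in the manner of Hatcher and Quinn \cite{HQ}. Stabilize so that the common index $i$ satisfies $n\ll i\ll N/2$, and so that the regular level sets of the $F_x$ are highly connected. Adding many squares of both signs achieves the latter, since each level set is then obtained from $\R^{N-1}$ by surgeries on spheres of large dimension and codimension.

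Choose a fiberwise gradient-like vector field. For $x\in\Int\Omega$, the level set $Z_x$ halfway between $c_0$ and $c_1$ contains the descending sphere $S_0\cong S^{i-1}$ of $c_0$ and the ascending sphere $S_1\cong S^{N-i-1}$ of $c_1$. They are disjoint for $x$ near $\pa\Omega$. Trivialize the pairs $(Z_x,S_1)$ over a slightly smaller disk $\Omega'$. Collapsing onto a normal fiber of $S_1$ gives a map
\[
\Omega'\times S^{i-1}\longrightarrow Z\longrightarrow S^i
\]
which is constant on the boundary. This is the family of attaching maps of the upper cell to the lower one, with the null-homotopy on the boundary given by disjointness. Its class in $\pi_{n-1}(\bS)$ is thus dual to $w(\cS(F))$, and vanishes.

The pair $(Z,Z\setminus S_1)$ is $(i-1)$-connected and $Z\setminus S_1$ is highly connected. By the Blakers--Massey theorem, the collapse identifies $\pi_{n+i-1}(Z,Z\setminus S_1)$ with $\pi_{n+i-1}(S^i)$. Relative to its boundary, $\Omega'\times S^{i-1}$ has one cell in each of the dimensions $n$ and $n+i-1$. So the family $S_0$ is homotopic, relative to $\pa\Omega'$, into $Z\setminus S_1$. Since $2(i-1)+n+1<N-1$, general position makes the homotopy a family of isotopies.

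Alter the vector field accordingly. There is now no trajectory descending from $c_0$ to $c_1$ over $B$, so the ascending disks of $c_1$ reach the top of $I$. The rearrangement construction of \cite[Theorem 4.1]{Milnor}, applied near these disks with $x$ as a parameter, raises the value of $c_1$ to $z_1^\sharp$.
\end{proof}

\subsection{Removing the obstruction}

\begin{Proposition}\label{prop:twist}
There is a twisted local system $(\bS,u)$ with $w(\cF_s^{\bS,u})=0$.
\end{Proposition}

\begin{proof}
The local system $E$ is classified by an element $\gamma\in\pi_{n-1}(BG)=\pi_{n-2}(\bS)$. Let $C\gamma=\bS\cup_\gamma e^{n-1}$. An extension of $V\otimes E$ is a null-homotopy of $\gamma\otimes V$, or equivalently a map $C\gamma\otimes V\to V$ extending the identity. So twisted local systems are the modules over the free associative algebra $\cR$ on the pointed spectrum $\bS\to C\gamma$. This algebra is obtained from $C\gamma$ by attaching cells of dimension at least $2n-2$. Hence $\pi_{n-1}\cR=\pi_{n-1}C\gamma$.

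The obstruction $w(\cF_s^{V,u})$ is a map $\Sigma^{n-1}V\to V$ which is natural in the module $V$. Evaluating it on the unit of $\cR$ gives an element $w\in\pi_{n-1}C\gamma$. By naturality, the obstruction acts on the homotopy groups of every module as multiplication by $w$. Let $m$ be the degree of $w$ on the top cell.

We claim that $m=\pm1$. Granting this, the unit and $w$ give an equivalence $\bS\vee S^{n-1}\simeq C\gamma$. The projection to $\bS$ is then a module structure on $\bS$ on which $w$ acts by zero, as required.

Suppose that a prime $p$ divides $m$, and let $\Bbbk=\mathbb{F}_p$. Since $n\geq3$, the system $\Bbbk\otimes E$ is constant. So $\Bbbk$-linear twisted local systems are ordinary local systems on $\Lambda\simeq S^n$, that is, complexes $V$ with a map $t\colon V[n-1]\to V$. On these $w$ acts by $mt=0$. Consider the trivial system $\Bbbk$, and the system $V'=\Bbbk\oplus\Bbbk[n-1]$ with $t\neq0$.

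Apply Lemma \ref{lem:cross}(1) and (S1) to the sheaves of these two systems. We obtain compactly supported sheaves microsupported in $\Lambda\cup T_R\Lambda$, where $R$ is so large that a horizontal hyperplane separates the two fronts. They vanish along that hyperplane. Let $\cA$ and $\cA'$ be the parts below it. The sheaf of $V'$ was built by tensoring the sheaf of $\Bbbk$ with $V'$ locally on $\Lambda$, and the later steps do not change microlocal types along $\Lambda$. Hence $\mu hom(\cA,\cA')$ is the local system $V'$.

By (S2), $\Hom(\cA,\cA)$ has rank one. It contains the identity, so $e=0$. The triangle \eqref{eq:sato} becomes
\[
V'[-n-1]\longrightarrow V'\longrightarrow C^*(\Lambda;V').
\]
The first term has cohomology in degrees $n+1$ and $2$, and the second in degrees $0$ and $1-n$. So the first map vanishes, and $H^*(\Lambda;V')$ has rank $4$. But this cohomology is computed by $V'\oplus V'[-n]$ with differential $t\neq0$, so it has rank $2$. This contradiction proves the claim.
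\end{proof}

\section{Tubes and the existence of a generating function}\label{sec:tubes}

\subsection{The Hatcher--Waldhausen map}
We recall some constructions from \cite{Waldhausen}; see also \cite{Kragh,AG}. A \emph{partition} is a closed codimension zero submanifold of $\R^N$ which agrees with a half-space $\{v_N\leq c\}$ outside a compact set. After stabilization, the partitions which are $h$-cobordisms on a low half-space form the space $\cH$. The \emph{tubes}, which are the partitions isotopic to a half-space with one trivially attached handle, form a space $\cT$. Adding a square to a defining function is one of the stabilization maps, and induces an isomorphism on the homotopy groups of $\cH$.

A linear subspace of $\R^{N-1}$ determines a \emph{rigid} tube, whose handle is attached along its unit sphere. This gives a map of fiber sequences
\[
\begin{CD}
G/O@>>>BO@>>>BG\\
@V{\hw}VV@VVV@|\\
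\cH@>>>\cT@>>>BG
\end{CD}
\]
which defines $\hw$. The map $\cH\to\cT$ places an $h$-cobordism beside a fixed handle. The map $\cT\to BG$ records the quotient of a tube by a low half-space.

The extension $u$ of Proposition \ref{prop:twist} is a stable fiber homotopy trivialization of $S^\xi$. The pair $(\xi,u)$ therefore defines an element $\upsilon\in\pi_{n-1}(G/O)$.

\subsection{Realizing the twist}
We realize $u$ by a smooth function, at the cost of a family of $h$-cobordisms which we carry off to infinity along a strip.

\begin{Proposition}\label{prop:hwzero}
$\hw(\upsilon)=0$.
\end{Proposition}

\begin{proof}
\emph{Step 1: the strip.} Let $\Delta$ be a thin half-infinite strip which leaves $D_0$ in the direction of increasing $x_1$ and misses $x_0$. Choose $L$ so that $\Lambda$ lies over $\{x_1<L-1\}$. We extend $g$ over $\Delta$ so that $g$ is constant for $x_1\geq L-1$, and so that
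\[
\Lambda^+=\Lambda\cup j^1(g|_\Delta)
\]
has no Reeb chord other than $a$. To do so, just beyond $D$ add to the function defining the sheet a function of $x_1$ which vanishes over $D$ and has positive derivative wherever it is non-zero. Continue so that $dg$, along the axis of $\Delta$, traces a generic arc in $\C^n$. Such an arc misses $f(K)$. Then make $\Delta$ thinner.

\emph{Step 2: a family of tubes.} By the definition of $\hw$, after stabilization there is a family of tubes $P_x$, $x\in D$, with the following properties. Its cochain spectra, relative to a low half-space, form the local system $u$. Near the closure of $A$, the tube $P_x$ consists of the rigid tube on $\xi_x$ and an $h$-cobordism $W_x$, placed in two halves of $\R^N$ separated by a vertical hyperplane. The family $W$ represents $\pm\hw(\upsilon)$. We may assume that $W_x$ is standard except over the interior of $\Delta$, where it is independent of $x_1$. Prolong $W$ along $\Delta$.

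\emph{Step 3: a function with one critical value.} Choose a family of functions $\kappa_0$ on these partitions, having the boundary as a regular top level, and equal to $v_N$ outside a compact set. Near the closure of $A$ we require that $\kappa_0=v_N$ near the separating hyperplane, and that the half containing the handle has a single critical point, of value $0$, near which $\kappa_0$ is a stabilization of $Q_x$. In the other half we require $\kappa_0=v_N$ where $W_x$ is standard. Write $v=(v',v_N)$ and put
\[
\kappa=\lambda(\kappa_0)+\sigma(x,v')\,\kappa_0 .
\]
Here $\lambda$ vanishes on an interval below the top level which contains $0$ and all critical values of $\kappa_0$ in its interior, and $\lambda'>0$ elsewhere. The function $\sigma\geq0$ is chosen as follows.
\begin{itemize}
\item It is locally constant in $v'$, except where $\kappa_0=v_N$.
\item It equals $1$ for large $|v'|$, on the handle half over $A$, and on the other half over $A\setminus\Delta$ and near the sides of $\Delta$.
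\item It vanishes near all critical points of $\kappa_0$, except the Morse point above.
\end{itemize}
Differentiation shows that a fiberwise critical point of $\kappa$ is either that Morse point or a point at which $\sigma=0$ and $\lambda'(\kappa_0)=0$. At all these points $\kappa=0$ and $d\kappa=0$. Scaling $\sigma$ to zero shows that passing the level $0$ of $\kappa$ turns a half-space into the given partition.

Now glue $g+\kappa$ to $h$ along the Morse points over $A$. After rescaling $v$ and translating it by a generic function of $x$, the new pieces are otherwise disjoint from $\cU$. We obtain a function $h^+$ with $\Lambda_{h^+}\subset\Lambda^+$.

Let $F$ be the double of $h^+$. We take $\alpha=1$ on the $h$-cobordisms over $\{x_1\leq L+1\}$, and let $\alpha$ decrease to $-1$ on $\{L+1\leq x_1\leq L+2\}$. Compute $\cS(F)$ by \eqref{eq:double}. The $h$-cobordisms contribute nothing, since they are acyclic and carry a single critical value. The tubes contribute $u_{\{g\leq z<g+s\}}$. Hence $\cS(F)=\cF_s^{\bS,u}$.

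\emph{Step 4: separation.} Increase $s$ using contact Hamiltonians which vanish near $\Lambda^+$, equal $1$ near $T_s\Lambda^+$, and depend only on $z$ for $x_1\geq L-1$. We cut them off far from the trajectory of $\Lambda_F$. Nothing crosses the hyperplane $\{x_1=L\}$, and $\Lambda_{F_s}$ stays in $\Lambda^+\cup T_s\Lambda^+$ over $\{x_1\leq L\}$.

By Lemma \ref{lem:lift} and (S1) we reach $s$ close to $\ell$, with $\cS(F_s)=\cF_s^{\bS,u}$. The two critical points in the box are Morse, and have the same index by \eqref{eq:index}. Since the obstruction vanishes, Lemma \ref{lem:cross}(2) applies. We then continue the isotopy in the same way to a large value $s=R$.

There is now a level $\zeta$ between the two copies which is regular for every fiber over $\{x_1\leq L\}$. The partitions $\{F_x\leq\zeta\}$ form a compactly supported family of $h$-cobordisms over this half-space. Its restriction to $\{x_1=L\}$ is therefore zero in $\pi_{n-1}\cH$.

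Over $\{x_1=L\}$ the level $g+s/2$ is regular throughout the deformation. So this restriction is stably homotopic to the family $\{F_x\leq g+s/2\}$ for the initial double. In that family the only critical set passed is $\Sigma_\kappa\times\{t_-\}$, and near it the function is $g+\kappa$ plus a positive square. The cobordism across this critical level is thus a product outside a copy of the stabilization of $W_x$. The position of the copy is immaterial, because the cross-section of $\Delta$ is contractible. So the family represents $\pm\hw(\upsilon)$, which must vanish.
\end{proof}

\begin{Theorem}\label{thm:gf}
For large $R$ there is a tame function which generates $\Lambda\cup T_R\Lambda$.
\end{Theorem}

\begin{proof}
Proposition \ref{prop:hwzero} and Theorem \ref{thm:hw} give $\upsilon=0$. Thus $\xi$ extends stably over $D$, by a vector bundle whose spheres induce $u$. After stabilization the family $Q_x$ extends accordingly, and $h$ extends to a function generating all of $\Lambda$. The sheaf of its double is $\cF_s^{\bS,u}$. Now apply Lemma \ref{lem:lift}, Lemma \ref{lem:cross}(2) and Lemma \ref{lem:lift} again, as in Step 4.
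\end{proof}

\section{A parallelizable filling and its signature}\label{sec:filling}

Fix $F$ as in Theorem \ref{thm:gf} and a level $\zeta$ between the two copies. The partitions $P_x=\{F_x\leq\zeta\}$ form a compactly supported bundle $P\to\R^n$ of $h$-cobordisms. Let $\tau\in\pi_n\cH$ be its class. We identify $K$ with $\Sigma_F\cap P$. The derivative of $\pa_vF$ trivializes its normal bundle in $\R^{n+N}$, and so gives $K$ a stable framing.

\subsection{The filling}

\begin{Lemma}\label{lem:gauss}
The map $Gf$ is null-homotopic. The trivialization of $TK\otimes\C$ given by $df$ is stably homotopic to the complexification of the framing above.
\end{Lemma}

\begin{proof}
Along $K$, the graph of $dF$ gives a Lagrangian monomorphism from $\R^{n+N}=TK\oplus\nu$ to $\C^n\times\C^N$, where $\nu$ is the normal bundle. Scaling $F$ to zero deforms it to the real inclusion. On the other hand, compose it with the symplectic map which multiplies $\R^N$ by $1/r$ and $i\R^N$ by $r$, and rescale $\nu$ by $1/r$. As $r\to\infty$ the result converges to $df\oplus i\,d(\pa_vF)$. Both statements follow.
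\end{proof}

\begin{Proposition}\label{prop:fill}
The framed manifold $K$ bounds a compact framed manifold $W$.
\end{Proposition}

\begin{proof}
Consider the fiberwise maps
\[
\psi_0(v)=v-\epsilon\nabla_vF,\qquad \psi_1(v)=v-Me_N .
\]
For $\epsilon$ small and $M$ large, both send $P$ into its interior. The fixed set of $\psi_0$ is $K$, and that of $\psi_1$ is empty. Outside a compact set, the linear homotopy between them stays in $\Int P$ and has no fixed points. Since the fibers of $P$ are contractible, it extends to a fiberwise homotopy $\psi_t\colon P\to\Int P$. After a perturbation, the zero set of $v-\psi_t(v)$ in $P\times[0,1]$ is a compact manifold with framed normal bundle. Its boundary is $K$, with the given framing.
\end{proof}

\subsection{Signature}

\begin{Proposition}\label{prop:sign}
If $n=4k-1$, then $\sigma(W)=0$.
\end{Proposition}

\begin{proof}
Since $\hw$ is a rational equivalence, $\tau$ has finite order $m$. Place $m$ translates of $F$ side by side over disjoint regions of $\R^n$. The resulting bundle of $h$-cobordisms is stably trivial. So after stabilization, a compactly supported fiberwise isotopy makes the function equal to $v_N$ near the level $\zeta$ and makes its sublevel set a half-space. Replace the function by $v_N$ above that level. We obtain a tame function $F'=v_N+b(x,v)$ which generates a union $K'$ of $m$ translates of $\Lambda$, with the same framings. Let $W'$ be the union of $m$ copies of $W$. We may assume that $N$ is large and odd.

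\emph{The difference function.} Let $\chi$ be a compactly supported function on $\R^N$, equal to $1$ on a large ball, whose derivative satisfies $\sup|b|\cdot\sup|d\chi|<1$. Put
\[
\delta(x,v,w)=v_N-w_N+b(x,v)\chi(w)-b(x,w)\chi(v).
\]
This function is linear outside a compact set, and changes sign under the involution $\iota$ which exchanges $v$ and $w$. It has the same critical points as $F'(x,v)-F'(x,w)$, and agrees with that function near them. They are the copy of $K'$ on the diagonal, at level $0$, and $m$ non-degenerate points at each of the levels $\pm\ell$. By \eqref{eq:index}, those at level $-\ell$ have index $\mu^-+(N-\mu^+)=N-1$.

Near $K'$ write $\delta=\Phi\cdot d$, where
\[
d=v-w,\qquad \Phi=\int_0^1\pa_vF'(x,w+td)\,dt .
\]
The map $(\Phi,d)$ is a submersion near $K'$, and $\iota$ acts on it by $(\Phi,d)\mapsto(\Phi,-d)$. It defines an equivariant tubular neighborhood $K'\times D^{2N}$.

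Compactify $\R^{n+2N}$ to a sphere and remove the interior of this neighborhood. Call the result $X$, and let $Y\subset X$ be the closure of $\{\delta=0\}$. It is a smooth hypersurface of dimension $2r$, where $r=N+2k-1$. As $N$ is odd, $\iota$ preserves its orientation. The coordinates $\Phi\pm d$ identify $\pa Y$ with $K'\times S^{N-1}\times S^{N-1}$, on which $\iota$ exchanges the two spheres. Form the closed manifold with involution
\[
\widehat Y=Y\cup\bigl(W'\times S^{N-1}\times S^{N-1}\bigr).
\]
We compute in two ways its equivariant signature $\sign(\iota,\widehat Y)$, which is the signature of the form $(\alpha,\beta)\mapsto\alpha\cdot\iota\beta$ on middle homology.

\emph{The fixed set.} It is the union of $W'\times S^{N-1}$ with the complement of a neighborhood of $K'$ in $S^{n+N}$. It is stably parallelizable, because the framing of $K'$ extends over $W'$. Its normal bundle in $\widehat Y$ is pulled back from $TS^{N-1}$, by the map which is the projection on the first piece and $\pa_vF'/|\pa_vF'|$ on the second. So the transverse self-intersection of the fixed set is a stably parallelizable closed $4k$-manifold. By the $G$-signature theorem, $\sign(\iota,\widehat Y)$ is the signature of this self-intersection \cite[Proposition 6.15]{AS}. Hence
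\[
\sign(\iota,\widehat Y)=0 .
\]

\emph{The homology.} The hypersurface $Y$ cuts $X$ into two pieces exchanged by $\iota$. Each is homotopy equivalent to $\{\delta<0\}$, and hence to a half-space with $m$ cells of dimension $N-1$ attached. Neither has homology in degree $r$. By Alexander duality, $X$ has reduced homology only in degrees $2N-1$ and $n+2N-1$, so $H_{r+1}(X)=0$. The Mayer--Vietoris sequence gives $H_r(Y)=0$, and so $\sign(\iota,Y)=0$.

The exchange involution on $S^{N-1}\times S^{N-1}$ has equivariant signature $\pm2$. Novikov additivity \cite[Proposition 7.1]{AS} now gives
\[
\sign(\iota,\widehat Y)=\pm2\,\sigma(W')=\pm2m\,\sigma(W).
\]
Comparing the two computations proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Part (1) follows from \eqref{eq:ES}, Lemma \ref{lem:gauss} and Proposition \ref{prop:fill}.

For (2), recall from \cite{KM} that $bP_{n+1}$ vanishes for even $n$, and is generated by the Kervaire sphere and has order at most $2$ for $n\equiv1\pmod4$. For $n=4k-1\geq7$, a homotopy sphere which bounds a parallelizable manifold of signature zero is standard. Proposition \ref{prop:sign} and the $h$-cobordism theorem therefore give (2) for $n\geq5$. For $n=3$ it follows from Perelman's theorem.

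For (3), the Gromov--Lees theorem \cite{Lees} classifies Lagrangian immersions of $S^n$ by trivializations of $TS^n\otimes\C$. Two of these differ by an element of $\pi_n(U(n))=\pi_n(U)$, which is $0$ for even $n$ and $\Z$ for odd $n$. Let $n$ be odd, and apply the constructions above to $f$ and to the Whitney immersion. By Lemma \ref{lem:gauss}, the difference is the image of the element $\alpha\in\pi_n(O)$ by which the two stable framings differ. If $n\equiv1\pmod4$, this group is finite, so the image is zero. If $n=4k-1$, glue the two fillings along $S^n$. The result is an almost parallelizable closed manifold whose signature is a non-zero multiple of $\alpha\in\pi_n(O)=\Z$, by the signature theorem \cite{KM}. It has signature zero by Proposition \ref{prop:sign}, so $\alpha=0$.\qed

\begin{Remark}\label{rem:Kervaire}
In Proposition \ref{prop:sign} we removed $\tau$ by taking $m$ copies of $\Lambda$. This is harmless for the signature, but it destroys the Kervaire invariant when $m$ is even. The group $\pi_n\cH$ can have $2$-torsion for $n\equiv1\pmod4$, for instance when $n=9$ \cite{Rognes}. We do not know whether an exotic Kervaire sphere can occur in Theorem \ref{thm:main}.
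\end{Remark}

\appendix
\section{The Hatcher--Waldhausen map on homotopy groups}\label{app}

\subsection{Reduction to the stable stems}
The space $G/O$ is simply connected. Let $m\geq2$, and suppose that an element of $\pi_m(G/O)$ is killed by $\hw$. It is torsion, by B\"okstedt's theorem \cite{Bokstedt}. Its image in $\pi_m(BO)$ is then a torsion element in the kernel of $J$, and so vanishes \cite{Adams}. Hence it comes from an element $x\in\pi_m(G)=\pi_m(\bS)$.

Let $[x]\in\pi_{m+1}A(*)$ be the image of $x$ under $BG=BGL_1(\bS)\to A(*)$. Waldhausen \cite{Waldhausen} identifies $\pi_m\cH$ with the cokernel of the unit $\pi_{m+1}\bS\to\pi_{m+1}A(*)$, in such a way that the image of $x$ under $\hw$ is the class of $\pm[x]$. Let $\cK\subset\pi_m(\bS)$ be the subgroup of those $x$ for which $[x]$ lies in the image of the unit. It contains the image of $J$, and we must show that it is no larger. We fix a prime $p$ and work $p$-locally.

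\subsection{The necklace operation}
Let $C$ be the subgroup of order $q=p^k$ in the circle group $\bT$, where $k\geq1$. Smash powers of self-maps of spheres define the norm $N_C\colon\Omega^\infty\bS\to\Omega^\infty\bS^C$. The tom Dieck splitting gives
\[
\bS^C\simeq\bS_{hC}\vee\bS^{C/C_p},
\]
where the second summand is included by inflation. The second component of $N_C$ is $N_{C/C_p}$. Let
\[
\theta_C=N_C-\infl N_{C/C_p}\colon\ \Omega^\infty\bS\longrightarrow\Omega^\infty\bS_{hC}
\]
be the first component, and let $\varepsilon\colon\bS_{hC}\to\bS$ be induced by $BC\to*$. Write $Q$ for the $p$-localization of $\Omega_0^\infty\bS$, and define the based map
\[
M_q\colon Q\to Q,\qquad M_q(Y)=\varepsilon\,\theta_C(1+Y).
\]
On finite sets, $\varepsilon\theta_C$ counts aperiodic necklaces of length $q$. The operation $M_q$ is an analogue for the sphere of the integral logarithm for $p$-adic group rings \cite{Oliver}.

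\begin{Lemma}\label{lem:trace}
If $x\in\cK$, then $[x]$ is the image of $\eta x$ under the unit, and $M_q(x)=0$ for all large $q$.
\end{Lemma}

\begin{proof}
Consider the trace $A(*)\to THH(\bS)^{h\bT}=\bS^{h\bT}$ \cite{BHM}. Its composite with the unit is the constant map $\bS\to\bS^{h\bT}$. Its restriction to $BG$ is the composite
\[
BG\longrightarrow(LBG)^{h\bT}\longrightarrow G^{h\bT}\subset\Omega^\infty\bS^{h\bT}
\]
of the inclusion of constant loops with the multiplication $LBG\simeq B^{cy}G\to G$; see \cite{BHM,Schlichtkrull}. Write $G=\Omega^\infty gl_1$, so that $B^{cy}G=\Omega^\infty(\bT_+\wedge gl_1)$. The first map is the equivalence $\Sigma gl_1\simeq(\bT_+\wedge gl_1)^{h\bT}$. So the composite is, up to sign, the circle transfer $\Sigma gl_1\to gl_1^{h\bT}$.

For a spectrum with a circle action, let $d$ denote the circle transfer followed by the map forgetting homotopy fixed points. For the trivial action $d=\eta$. Thus the underlying trace of $[x]$ is $\eta x$. For $x\in\cK$ this gives the first claim, and shows that the transfer of $x$ is the constant class $\eta x$.

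The transfer for $\bT$ is the transfer for $C$ followed by that for $\bT/C$. In $gl_1$, the transfer for $C$ is $N_C$. Restricting to $C$, we obtain
\begin{equation}\label{eq:dN}
d(N_Cx)=\eta x\quad\text{in }\pi_{m+1}(gl_1^{hC}),
\end{equation}
where $d$ refers to the action of $\bT/C$. For $m\geq2$, the operator $d$ on $\pi_m$ is the action map precomposed with a fixed map $S^{m+1}\to\bT_+\wedge S^m$. It therefore depends only on the underlying pointed space with its circle action. So \eqref{eq:dN} also holds in $\pi_{m+1}(\bS^{hC})$.

Apply the same argument to $C/C_p\subset\bT/C_p$, inflate, and subtract. We find that $d$ kills the image of $\theta_C(x)$ under the norm map $\bS_{hC}\to\bS^{hC}$. This map is $\bT/C$-equivariant, and is injective on homotopy groups by the Segal conjecture \cite{Carlsson}. Hence $d\,\theta_C(x)=0$ in $\pi_{m+1}(\bS_{hC})$.

On $\bS_{hC}$, the operator $d$ is the projection $\Sigma\bS_{hC}\to\Sigma\bS_{h\bT}$ followed by the transfer $\Sigma\bS_{h\bT}\to\bS_{hC}$. As $q$ varies, these transfers induce a $p$-adic equivalence $\Sigma\bS_{h\bT}\to\operatorname{holim}_q\bS_{hC}$ \cite{BHM}. For large $q$ the transfer is therefore injective on the finite $p$-torsion subgroup of $\pi_m(\bS_{h\bT})$. The image of $\theta_C(x)$ lies in that subgroup, so it vanishes. Since $\varepsilon$ factors through $\bS_{h\bT}$, we get $M_q(x)=0$.
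\end{proof}

\subsection{The cokernel of $J$}
Let $j$ be the connective image of $J$ spectrum at $p$, the fiber of $\psi^l-1\colon ko\to bspin$. Here $l=3$ if $p=2$, and otherwise $l$ generates $(\Z/p^2)^\times$. Let $r\colon Q\to\Omega_0^\infty j$ be the unit, an infinite loop map. We use the following standard facts.
\begin{itemize}
\item The map $r$ has a homotopy section $s$. After translation to the components of degree one, $J\colon SO\to SG$ factors through $s$. For $m\geq2$, $r$ maps the image of $J$ onto the kernel of $\pi_mj\to\pi_mko$. See \cite[Chapters V and VIII]{May} and \cite[Chapter 5]{MM}.
\item For a finite $p$-group $H$ we have $[BH,Q]=I(H)\otimes\Z_p$, where $I(H)$ is the augmentation ideal of the Burnside ring \cite{Carlsson}. An element $Y$ is determined by its \emph{marks} $Y(H')\in\Z_p$ at the subgroups $H'\leq H$. For a finite $H$-set these are the numbers of fixed points.
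\item By the Atiyah--Segal completion theorem, the image of $Y$ in $ko^0(BH)$ vanishes if and only if its marks at all cyclic subgroups vanish. Also $[BH,Spin]\subset KO^{-1}(BH)$ is killed by $2$.
\end{itemize}

Let $H$ be a non-cyclic $p$-group. Call $Y\in[BH,Q]$ \emph{concentrated} if its marks at all proper subgroups vanish. Its remaining mark $y=Y(H)$ is congruent to $Y(1)=0$ modulo $p$.

\begin{Lemma}\label{lem:marks}
Let $Y$ be concentrated, with mark $y$.
\begin{enumerate}
\item If $p$ is odd, then $r(Y)=0$. If $p=2$, then $r(Y)=0$ if and only if $y\in4\Z_2$.
\item If $r(Y)=0$, then $Y-M_q(Y)$ is concentrated, with mark in $py\Z_p$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) The image of $Y$ in $ko^0(BH)$ vanishes, so $r(Y)$ comes from $[BH,Spin]$. It is therefore zero for odd $p$, and killed by $2$ for $p=2$.

Let $p=2$, let $\Phi$ be the Frattini subgroup of $H$, and let $V$ be the real regular representation of $H/\Phi$. The self-map $-1$ of $S^V$ defines a class $\omega\in[BH,SG]$ in the image of $[BH,SO]$, hence in the image of $s$. Its mark at $H'$ is $(-1)^{[H:H'\Phi]}$. This is $-1$ for $H'=H$ and $1$ otherwise. So $\omega=1-Y_0$, where $Y_0$ is concentrated with mark $2$. As $\omega$ is a non-trivial class in the image of $s$, we have $r(Y_0)\neq0$. Since $Y=(y/2)Y_0$, the claim follows.

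(2) By continuity it suffices to compute the marks of $M_q(Y)$ for integral $Y$. Then $u=1+Y$ is the class of an $H$-equivariant stable self-map of a sphere. The class $Z=N_Cu-\infl N_{C/C_p}u$ is a virtual $(H\times C)$-set which is free over $C$, and $M_q(Y)=Z/C$. The mark of $Z/C$ at $H'$ is
\[
\frac1q\sum_{\varphi\colon H'\to C}Z(\operatorname{graph}\varphi).
\]
The mark of $N_Cu$ at the graph of $\varphi$ is $u(\ker\varphi)^{q/|\varphi(H')|}$. That of $\infl N_{C/C_p}u$ is given by the same formula for the composite $H'\to C/C_p$. All marks of $u$ at proper subgroups equal $1$, so $M_q(Y)$ is concentrated.

Let $p^\rho$ be the number of homomorphisms $H\to C_p$. Since $H$ is not cyclic, $\rho\geq2$. The formula gives
\[
M_q(Y)(H)=\frac{(1+y)^q-1}{q}-p^{\rho-1}\,\frac{(1+y)^{q/p}-1}{q/p}.
\]
Now suppose $r(Y)=0$, so that $y\in p\Z_p$, and $y\in4\Z_2$ if $p=2$. Then $y^i/i\in py\Z_p$ for all $i\geq2$. Each of the two fractions has the form $y+\sum_{i\geq2}c_iy^i/i$ with integers $c_i$, and so lies in $y+py\Z_p$. Hence $M_q(Y)(H)\in y+py\Z_p$.
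\end{proof}

\begin{Lemma}\label{lem:inj}
If $x\in\pi_m(Q)$ satisfies $r(x)=0$ and $M_q(x)=0$ for some $q$, then $x=0$.
\end{Lemma}

\begin{proof}
Consider the self-map $\Theta=(\id-sr)\circ(\id-M_q)$ of $Q$. It fixes $x$, and $r\Theta$ is null-homotopic. For a finite $p$-group $P$, it acts continuously on the compact group $[BP,Q]$. Let
\[
\mathcal{L}=\bigcap_N\Theta^N[BP,Q].
\]
By compactness $\Theta(\mathcal{L})=\mathcal{L}$. In particular $r$ vanishes on $\mathcal{L}$.

We show, by induction on the order of $H\leq P$, that all elements of $\mathcal{L}$ have mark zero at $H$. For cyclic $H$ this follows from the vanishing of $r$. For non-cyclic $H$, the restrictions to $H$ of the elements of $\mathcal{L}$ are concentrated, by induction, and are killed by $r$. Lemma \ref{lem:marks} shows that on these restrictions $\Theta$ agrees with $\id-M_q$, and that it strictly increases the valuation of every non-zero mark at $H$. As $\Theta$ maps $\mathcal{L}$ onto itself, these marks are all zero. Thus $\mathcal{L}=\{0\}$, and so $\Theta^NX\to0$ in the $p$-adic topology for every $X\in[BP,Q]$.

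By the Barratt--Priddy--Quillen theorem and transfer to a Sylow subgroup, there are a finite $p$-group $P$, a based map $X\colon BP\to Q$ and a class $c\in\pi_m^s(BP)$ such that $X_*c$ is the stable Hurewicz image of $x$. For every based self-map $\psi$ of $Q$ we then have $\psi_*x=\langle\psi\circ X,c\rangle$, for the bilinear pairing of stable cohomotopy with stable homotopy. This pairing takes values in the finite $p$-group $\pi_m(Q)$. Hence $x=\langle\Theta^NX,c\rangle=0$ for large $N$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:hw}}
Let $x\in\cK$ be $p$-primary. The composite $BG\to A(*)\to K(\Z)$ factors through $BGL_1(\Z)$, so it kills $x$. By Lemma \ref{lem:trace}, the unit $\bS\to K(\Z)$ kills $\eta x$.

Suppose that $x$ has non-zero image in $\pi_mko$. Then $p=2$ and $m\equiv1$ or $2\pmod8$. In the first case $\eta x$ has non-zero image in $\pi_{m+1}ko$, and in the second it has non-zero real $e$-invariant \cite{Adams}. Both invariants factor through $K_{m+1}(\Z)$ \cite{Quillen}, which is a contradiction.

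So $x$ maps to zero in $\pi_mko$, and $r(x)=r(x')$ for some $x'$ in the image of $J$. The difference $x-x'$ lies in $\cK$ and is killed by $r$. By Lemmas \ref{lem:trace} and \ref{lem:inj} it vanishes. Thus $\cK$ is the image of $J$, as required.\qed

\begin{thebibliography}{99}

\bibitem{Abouzaid} M.~Abouzaid, \emph{Framed bordism and Lagrangian embeddings of exotic spheres}, Ann. of Math. 175 (2012).

\bibitem{AACK} M.~Abouzaid, D.~\'Alvarez-Gavela, S.~Courte and T.~Kragh, \emph{Normal invariant of nearby Lagrangians via twisted derivative}, arXiv:2505.12515.

\bibitem{ACGK} M.~Abouzaid, S.~Courte, S.~Guillermou and T.~Kragh, \emph{Twisted generating functions and the nearby Lagrangian conjecture}, Duke Math. J. 174 (2025).

\bibitem{Adams} J.~F.~Adams, \emph{On the groups $J(X)$, IV}, Topology 5 (1966).

\bibitem{AG} D.~\'Alvarez-Gavela, \emph{Framed bordism of Lagrangian homotopy spheres via generating functions}, arXiv:2606.02409.

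\bibitem{AS} M.~F.~Atiyah and I.~M.~Singer, \emph{The index of elliptic operators, III}, Ann. of Math. 87 (1968).

\bibitem{Bokstedt} M.~B\"okstedt, \emph{The rational homotopy type of $\Omega\mathrm{Wh}^{\mathrm{Diff}}(*)$}, Lecture Notes in Math. 1051, Springer, 1984.

\bibitem{BHM} M.~B\"okstedt, W.~C.~Hsiang and I.~Madsen, \emph{The cyclotomic trace and algebraic $K$-theory of spaces}, Invent. Math. 111 (1993).

\bibitem{Carlsson} G.~Carlsson, \emph{Equivariant stable homotopy and Segal's Burnside ring conjecture}, Ann. of Math. 120 (1984).

\bibitem{Chekanov} Yu.~Chekanov, \emph{Critical points of quasi-functions and generating families of Legendrian manifolds}, Funct. Anal. Appl. 30 (1996).

\bibitem{CS} S.~Courte and V.~Shende, \emph{A topological classification of generating functions}, arXiv:2606.00687.

\bibitem{EEMS} T.~Ekholm, Y.~Eliashberg, E.~Murphy and I.~Smith, \emph{Constructing exact Lagrangian immersions with few double points}, Geom. Funct. Anal. 23 (2013).

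\bibitem{EES} T.~Ekholm, J.~Etnyre and M.~Sullivan, \emph{Non-isotopic Legendrian submanifolds in $\R^{2n+1}$}, J. Differential Geom. 71 (2005).

\bibitem{EKS} T.~Ekholm, T.~Kragh and I.~Smith, \emph{Lagrangian exotic spheres}, J. Topol. Anal. 8 (2016).

\bibitem{ES1} T.~Ekholm and I.~Smith, \emph{Exact Lagrangian immersions with a single double point}, J. Amer. Math. Soc. 29 (2016).

\bibitem{ES2} T.~Ekholm and I.~Smith, \emph{Exact Lagrangian immersions with one double point revisited}, Math. Ann. 358 (2014).

\bibitem{Gromov} M.~Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985).

\bibitem{Guillermou} S.~Guillermou, \emph{Sheaves and symplectic geometry of cotangent bundles}, Ast\'erisque 440 (2023).

\bibitem{GKS} S.~Guillermou, M.~Kashiwara and P.~Schapira, \emph{Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems}, Duke Math. J. 161 (2012).

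\bibitem{HQ} A.~Hatcher and F.~Quinn, \emph{Bordism invariants of intersections of submanifolds}, Trans. Amer. Math. Soc. 200 (1974).

\bibitem{KM} M.~Kervaire and J.~Milnor, \emph{Groups of homotopy spheres, I}, Ann. of Math. 77 (1963).

\bibitem{Kragh} T.~Kragh, \emph{Generating functions in $\R^{2n}$ and the Hatcher--Waldhausen map}, arXiv:1804.02557.

\bibitem{Kuo} C.~Kuo, \emph{Wrapped sheaves}, arXiv:2102.06791.

\bibitem{Lees} J.~A.~Lees, \emph{On the classification of Lagrange immersions}, Duke Math. J. 43 (1976).

\bibitem{Li} W.~Li, \emph{Estimating Reeb chords using microlocal sheaf theory}, arXiv:2106.04079.

\bibitem{MM} I.~Madsen and R.~J.~Milgram, \emph{The classifying spaces for surgery and cobordism of manifolds}, Ann. of Math. Studies 92, 1979.

\bibitem{May} J.~P.~May, with F.~Quinn, N.~Ray and J.~Tornehave, \emph{$E_\infty$ ring spaces and $E_\infty$ ring spectra}, Lecture Notes in Math. 577, Springer, 1977.

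\bibitem{Milnor} J.~Milnor, \emph{Lectures on the $h$-cobordism theorem}, Princeton University Press, 1965.

\bibitem{NS} D.~Nadler and V.~Shende, \emph{Sheaf quantization in Weinstein symplectic manifolds}, arXiv:2007.10154.

\bibitem{Oliver} R.~Oliver, \emph{Whitehead groups of finite groups}, Cambridge University Press, 1988.

\bibitem{PS} N.~Porcelli and I.~Smith, \emph{Bordism of flow modules and exact Lagrangians}, arXiv:2401.11766.

\bibitem{Quillen} D.~Quillen, \emph{Letter from Quillen to Milnor on $\mathrm{Im}(\pi_iO\to\pi_i^s\to K_i\Z)$}, Lecture Notes in Math. 551, Springer, 1976.

\bibitem{Rognes} J.~Rognes, \emph{Two-primary algebraic $K$-theory of pointed spaces}, Topology 41 (2002).

\bibitem{Schlichtkrull} C.~Schlichtkrull, \emph{Units of ring spectra and their traces in $K$-theory}, Geom. Topol. 8 (2004).

\bibitem{Waldhausen} F.~Waldhausen, \emph{Algebraic $K$-theory of spaces, a manifold approach}, in: Current trends in algebraic topology, Part 1, CMS Conf. Proc. 2, 1982.

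\bibitem{Weiss} M.~Weiss, \emph{Pinching and concordance theory}, J. Differential Geom. 38 (1993).

\end{thebibliography}

\end{document}
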